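\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mb}{\mathbf}
\newcommand{\bdim}{\mathbf{dim}\,}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\lcm}{lcm}

\title[Torus Localisation and Quantum Positivity]{Torus Localisation and Positivity for Quantum Cluster Algebras of Acyclic Type}
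\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To each variety of flags in an exceptional representation of an acyclic valued quiver we attach a graded ring, defined by torus fixed points and equivariant Euler classes. We show that its Hilbert series counts the flags over every finite field. It follows that Grassmannians of rigid valued representations have counting polynomials with non-negative coefficients, as conjectured by Rupel. We then prove the quantum positivity conjecture, with respect to every seed, for all skew-symmetrisable quantum cluster algebras which have an acyclic seed.
\end{abstract}

\maketitle

\section*{Introduction}

Quantum cluster algebras were introduced by Berenstein and Zelevinsky \cite{BZ}. They are generated by cluster variables, and each of these is a Laurent polynomial in the variables of any given seed, with coefficients in $\Z[v^{\pm1/2}]$. The positivity conjecture predicts that the coefficients lie in $\N[v^{\pm1/2}]$.

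If the seed is acyclic, the coefficients count subrepresentations over finite fields. For instance, let $M_1$ be a plane over $\F_{q^3}$, let $M_2$ be a five-dimensional space over $\F_{q^2}$, and let $M_2\to M_1$ be an $\F_q$-linear map such that the resulting representation has no self-extensions. The number of pairs of lines $U_1\subset M_1$, $U_2\subset M_2$ such that $U_2$ is mapped to $U_1$ is
\[ (1+q^3)(1+q^2). \]
Since different fields are involved, such a count is a twisted trace on cohomology rather than a Poincar\'e polynomial, and there is no formal reason for its positivity. Indeed, the same quiver has $q^2-q+1$ indecomposable representations of dimension $(1,1)$.

We can nevertheless write down a ring which explains the above answer. Take the cohomology $\C[x,y]/(x^2,y^5)$ of $\mathbb{P}^1\times\mathbb{P}^4$, give $x$ degree $3$ and $y$ degree $2$, and regard $x^2-y^3$ as the Euler class of the incidence condition. The quotient by the annihilator of this class is $\C[x,y]/(x^2,y^2)$, whose Hilbert series is $(1+q^3)(1+q^2)$. Our aim is to show that this recipe always works, and to deduce the positivity conjecture for all quantum cluster algebras with an acyclic seed (Theorem~\ref{thm:main}).

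Our use of local indices follows the work of Lanini and P\"utz \cite{LP} on cyclic quiver Grassmannians. Building on \cite{Gon}, they describe cohomology through torus fixed points, Euler classes and local indices. Their torus has an extra parameter which rescales the structure maps of the representation, and so makes it graded. A local index serves as the \emph{definition} of our ring. A finite rotation, which resembles their extra parameter, tells us at which point to evaluate the index in order to prove that it vanishes.

Let us recall what was known. Positivity at $v=1$ is due to Lee and Schiffler \cite{LS} for skew-symmetric matrices, and to Gross, Hacking, Keel and Kontsevich \cite{GHKK} for skew-symmetrisable ones. In the quantum skew-symmetric case it was proved by Qin \cite{Qin12} with respect to an acyclic seed, by Kimura and Qin \cite{KQ} for all seeds of acyclic type, and by Davison \cite{Dav} in general. In the quantum skew-symmetrisable case it is known in rank two \cite{Rup12} and for orbifolds \cite{Hua}. The usual route through a positive basis meets an obstacle here, since quantum greedy elements can have negative coefficients \cite{LLRZ}.

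For acyclic valued quivers, Rupel \cite{Rup15} proved that counting polynomials exist and conjectured their positivity. In \cite{RupF} he made the stronger conjecture that rigid representations give irreducible characters of quiver Hecke algebras. We obtain the latter for exceptional representations. For recent work on cluster characters we refer to \cite{Fei,FZ}. To our knowledge, quantum positivity for general acyclic valued quivers was open, even with respect to the acyclic seed. We do not treat cluster algebras without an acyclic seed.

The paper is organised as follows. Section~\ref{sec:valued} collects facts on valued quivers and characterises the flag counts of an exceptional representation. In Section~\ref{sec:fixed} we define our rings and let the quiver Hecke algebra act on them. Section~\ref{sec:rotation} contains the localisation argument, and Section~\ref{sec:count} identifies the Hilbert series with the point counts (Theorem~\ref{thm:count}). In Section~\ref{sec:cluster} we pass from the acyclic seed to all the others. We return to the above example in Section~\ref{sec:special} and close with some open problems.

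\section{Generalities on Valued Quivers}\label{sec:valued}

\subsection{Representations and Flags}
Let $C=(c_{ij})_{i,j\in I}$ be a generalised Cartan matrix, and let $d_i$ be positive integers with $d_ic_{ij}=d_jc_{ji}$. We fix an acyclic orientation of the pairs $\{i,j\}$ with $c_{ij}<0$, and number $I=\{1,\dots,n\}$ so that $i<j$ for every arrow $j\to i$. Put
\[ m=\lcm(d_1,\dots,d_n),\qquad l_{ij}=\lcm(d_i,d_j),\qquad g_{ij}=\gcd(|c_{ij}|,|c_{ji}|), \]
so that $d_i|c_{ij}|=g_{ij}l_{ij}$ whenever $c_{ij}<0$. For a prime power $q$, let $K_i=\F_{q^{d_i}}\subseteq\F_{q^m}$.

\begin{defi}
A \textbf{representation} $M$ over $\F_q$ consists of finite-dimensional $K_i$-vector spaces $M_i$ and, for every arrow $j\to i$, of $g_{ij}$ maps $M_j\to M_i$ which are linear over $K_i\cap K_j$. Its \textbf{dimension vector} is $\bdim M=\sum_i(\dim_{K_i}M_i)\alpha_i$. It is \textbf{rigid} if $\Ext^1(M,M)=0$, and \textbf{exceptional} if it is also indecomposable.
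\end{defi}

The representations form a hereditary category. Its Euler form $\dim_{\F_q}\Hom-\dim_{\F_q}\Ext^1$ is given by $\langle\alpha_i,\alpha_i\rangle=d_i$, by $\langle\alpha_j,\alpha_i\rangle=d_ic_{ij}$ for $j\to i$, and by zero on the remaining pairs. We write $(a,b)=\langle a,b\rangle+\langle b,a\rangle$.

We need the following facts from \cite{Rin} and \cite[\S4]{HK}. An exceptional representation is determined by its dimension vector, and its endomorphism ring is isomorphic to one of the fields $K_i$. The dimension vectors which occur do not depend on $q$. They are real roots of the Kac--Moody algebra of $C$, and are called \textbf{real Schur roots}.

A \textbf{word} $\nu=\nu_1\cdots\nu_r$ in the alphabet $I$ has weight $\sum_a\alpha_{\nu_a}$. We set
\[ \delta(\nu)=\sum_{a<b}\langle\alpha_{\nu_a},\alpha_{\nu_b}\rangle, \]
and denote by $\Fl_\nu(M)$ the set of chains of subrepresentations $0=U_0\subset\dots\subset U_r=M$ with $\bdim U_a/U_{a-1}=\alpha_{\nu_a}$. As usual, $\Gr_e(M)$ is the set of subrepresentations of dimension vector $e$. We write $o(e)$ for the sorted word $1^{e_1}\cdots n^{e_n}$.

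\subsection{Characters}
Let $[a]_i=(v^{d_ia}-v^{-d_ia})/(v^{d_i}-v^{-d_i})$ and $[e]!=\prod_i[e_i]_i!$.

\begin{defi}
A function $\chi$ on the words of weight $\beta$ is a \textbf{Serre function} if, for all $i\neq j$ and all words $\nu',\nu''$ of suitable weights,
\[ \sum_{k=0}^{1-c_{ij}}(-1)^k\begin{bmatrix}1-c_{ij}\\k\end{bmatrix}_i\chi\big(\nu'\,i^k\,j\,i^{1-c_{ij}-k}\,\nu''\big)=0. \]
\end{defi}

For $M$ of dimension vector $\beta$ and $v=\sqrt q$, put $\ch M(\nu)=v^{-\delta(\nu)}|\Fl_\nu(M)|$. Up to a factor depending only on $\beta$, this is the coefficient of $M$ in a product of simple objects in the twisted Hall algebra. Hence $\ch M$ is a Serre function, by Ringel's theorem that these objects satisfy the quantum Serre relations (see \cite{Gre}). By our numbering of the vertices, the flags of type $o(e)$ are just tuples of complete flags of $K_i$-subspaces. Thus
\begin{equation}\label{eq:sorted}
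\ch M\big(o(e)\,o(\beta-e)\big)=[e]!\,[\beta-e]!\;v^{-\langle e,\beta-e\rangle}\,|\Gr_e(M)|.
\end{equation}
In particular, $\ch M(o(\beta))=[\beta]!$.

The next lemma is a perturbation of Schofield's stability condition \cite{Sch}.

\begin{lem}\label{lem:theta}
Let $\beta$ be a real Schur root. There is a linear form $\theta\colon\mathbb{R}^I\to\mathbb{R}$ such that:
\begin{enumerate}
\item $\theta(\beta)=0$, and $\theta(e)\ne0$ for all $e\in\N^I$ with $0<e<\beta$;
\item for every $q$, each proper non-zero subrepresentation $U$ of the exceptional representation $M$ of dimension vector $\beta$ has $\theta(\bdim U)>0$.
\end{enumerate}
\end{lem}
\begin{proof}
The space $\Ext^1(U,M)$ is a quotient of $\Ext^1(M,M)=0$, and $\Hom(M,U)=0$ because $\mathrm{End}(M)$ is a field. So $\langle\bdim U,\beta\rangle>0\ge\langle\beta,\bdim U\rangle$, and the form $\langle-,\beta\rangle-\langle\beta,-\rangle$ satisfies (2) and vanishes on $\beta$. A real root is indivisible, so none of the finitely many $e$ in (1) is proportional to $\beta$. A small generic perturbation, among the forms vanishing on $\beta$, therefore has both properties.
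\end{proof}

We fix such a $\theta$, and call a word of weight $\beta$ \textbf{forbidden} if it has a prefix whose weight $e$ satisfies $\theta(e)<0$. By (2), $\ch M$ vanishes on forbidden words. This property almost determines $\ch M$, by an argument familiar from the theory of cuspidal modules \cite{Lec,TW}.

\begin{lem}\label{lem:unique}
The space of Serre functions of weight $\beta$ which vanish on all forbidden words has dimension at most one. This holds over $\Q(v)$, and over $\C$ for all but finitely many values of $v$.
\end{lem}
\begin{proof}
The space is defined by linear equations over $\Z[v^{\pm1}]$, so it suffices to treat $v=1$. In this case a Serre function is a linear form on $U(\mathfrak n)_\beta$, where $\mathfrak n$ is the positive part of the Kac--Moody algebra \cite[Theorem~9.11]{Kac}. Choose a basis of $\mathfrak n$ consisting of root vectors, and order it so that the roots with $\theta<0$ come first.

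Consider a PBW monomial of weight $\beta$ with at least two factors. The values of $\theta$ on its factors are non-zero and add up to zero, so the first factor has $\theta<0$. The monomial is therefore a linear combination of forbidden words. Since $\beta$ is real, there is just one other PBW monomial of weight $\beta$.
\end{proof}

\section{Torus Fixed Points and Local Indices}\label{sec:fixed}

\subsection{Euler Classes}
For $c_{ij}<0$ we fix polynomials
\[ Q_{ij}(x,y)=Q_{ji}(y,x)=\pm\big(x^{l_{ij}/d_i}-y^{l_{ij}/d_j}\big)^{g_{ij}}, \]
with any choice of signs, and we put $Q_{ij}=1$ if $c_{ij}=0$. They do not involve the orientation. Let $E_{ij}=Q_{ij}$ if there is an arrow $i\to j$, and $E_{ij}=1$ for all other pairs $(i,j)$.

Let $\nu$ be a word of weight $\beta$ and length $r$. The diagonal torus acts on the product of the complete flag varieties of the spaces $\C^{\beta_i}$. We identify its fixed points with the bijections
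\[ \varphi\colon\{1,\dots,r\}\to\{(i,k)\mid i\in I,\ 1\le k\le\beta_i\} \]
such that the first entry of $\varphi(a)$ is $\nu_a$. We give the equivariant parameter $z_{(i,k)}$ degree $d_i$, and grade $\mathrm{Pol}_\nu=\C[x_1,\dots,x_r]$ by $\deg x_a=d_{\nu_a}$. The restriction $f|_\varphi$ of a rational function $f$ is obtained by substituting $x_a=z_{\varphi(a)}$.

\begin{defi}
The \textbf{Euler class} of $\nu$ and the \textbf{local index} of $f\in\mathrm{Pol}_\nu$ are
\[ \Eu_\nu=\frac{\prod_{a<b,\ \nu_a=\nu_b}(x_a-x_b)}{\prod_{a<b}E_{\nu_a\nu_b}(x_a,x_b)},\qquad
\Ind_\nu(f)=\sum_\varphi\frac{f|_\varphi}{\Eu_\nu|_\varphi}. \]
\end{defi}

The degree of $\Eu_\nu$ is $\delta(\nu)$. The index is the antisymmetrisation of a polynomial divided by a product of Vandermonde determinants, so it is a polynomial in $z$. For homogeneous $f$ it has degree $\deg f-\delta(\nu)$. We write $\int_\nu f$ for its constant term.

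\begin{defi}
The \textbf{cohomology ring} of $\nu$ is the graded ring
\[ H_\nu=\mathrm{Pol}_\nu\big/\big\{f\ \big|\ \textstyle\int_\nu fg=0\text{ for all }g\in\mathrm{Pol}_\nu\big\}. \]
Its Hilbert series is denoted by $h_\nu(q)$.
\end{defi}

The ring $H_\nu$ vanishes in degrees above $\delta(\nu)$, so $h_\nu\in\N[q]$. For $\nu=o(\beta)$ the denominator of $\Eu_\nu$ is $1$, and $H_\nu$ is a tensor product of coinvariant algebras of symmetric groups. Hence
\begin{equation}\label{eq:top}
v^{-\delta(o(\beta))}h_{o(\beta)}(v^2)=[\beta]!.
\end{equation}

\subsection{Action of the Quiver Hecke Algebra}\label{sec:klr}
Let $R(\beta)$ be the quiver Hecke algebra over $\C$ attached to the polynomials $Q_{ij}$ \cite{KL1,KL2,Rou}. It does not depend on the orientation. It acts faithfully on $\bigoplus_\nu\mathrm{Pol}_\nu$, where $\nu$ runs over the words of weight $\beta$ \cite[\S3.2]{Rou}. Its generators are the projections to the summands, the multiplications by the $x_a$, and operators $\tau_a\colon\mathrm{Pol}_\nu\to\mathrm{Pol}_{s_a\nu}$ given by
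\[ \tau_af=\begin{cases}(s_af-f)/(x_a-x_{a+1})&\text{if }\nu_a=\nu_{a+1},\\ E_{\nu_a\nu_{a+1}}(x_{a+1},x_a)\,s_af&\text{otherwise.}\end{cases} \]
Here $s_a$ is the transposition of $a$ and $a+1$. The action is graded if a homogeneous $f\in\mathrm{Pol}_\nu$ is placed in degree $2\deg f-\delta(\nu)$.

From now on, modules are graded and finite-dimensional. The character $\ch L(\nu)\in\N[v^{\pm1}]$ of a module $L$ is the graded dimension of its $\nu$-component, and we say that $\nu$ is a word of $L$ if it is non-zero.

We view characters as linear combinations of words and multiply them by the \textbf{shuffle product}. The product $\nu*\nu'$ is the sum of all shuffles of $\nu$ and $\nu'$, each with a coefficient $v^{\kappa/2}$. Every pair consisting of a letter $i$ of $\nu$ and a letter $j$ of $\nu'$ contributes to $\kappa$: it contributes $(\alpha_i,\alpha_j)$ if $j$ precedes $i$ in the shuffle, and $-(\alpha_i,\alpha_j)$ otherwise.

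We use the following results from \cite[\S\S2.5, 2.6, 3.2]{KL1} and \cite{KL2}; see \cite{Lec} for the shuffle description of the quantum group.
\begin{itemize}
\item[(H1)] Characters are Serre functions, and they lie in the $\Q(v^{1/2})$-subalgebra generated by the one-letter words.
\item[(H2)] The product of two characters is a character, up to a power of $v^{1/2}$.
\item[(H3)] $\ch L(i_1^{a_1}\cdots i_s^{a_s})$ belongs to $[a_1]_{i_1}!\cdots[a_s]_{i_s}!\cdot\N[v^{\pm1}]$.
\item[(H4)] Let $L$ be simple, let $i\in I$, and let $a$ be maximal such that a word of $L$ begins with $i^a$. There is a simple module $L'$ with $\ch L(i^a\nu)=[a]_i!\ch L'(\nu)$ for all $\nu$. No word of $L'$ begins with $i$, every word of $L$ is a shuffle of $i^a$ with a word of $L'$, and the pair $(a,L')$ determines $L$.
\end{itemize}

\begin{prop}\label{prop:module}
The space $L(\beta)=\bigoplus_\nu H_\nu$ is an $R(\beta)$-module, with $\ch L(\beta)(\nu)=v^{-\delta(\nu)}h_\nu(v^2)$.
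\end{prop}
\begin{proof}
The subspace by which we divide is stable under the projections and under the $x_a$. For the $\tau_a$ it suffices to prove that
\begin{equation}\label{eq:adjoint}
\Ind_{s_a\nu}\big((\tau_af)\,g\big)=\Ind_\nu\big(f\,(\tau_ag)\big)\qquad(f\in\mathrm{Pol}_\nu,\ g\in\mathrm{Pol}_{s_a\nu}).
\end{equation}
Let $i=\nu_a$ and $j=\nu_{a+1}$, and let $G$ be the product of the factors of $\Eu_\nu^{-1}$ which come from pairs other than $(a,a+1)$.

If $i=j$, then $s_aG=G$, and the left-hand side is the sum of the restrictions of $(s_af-f)\,g\,G/(x_a-x_{a+1})^2$. Applying $s_a$ to the term containing $s_af$ permutes the fixed points and gives the right-hand side.

If $i\neq j$, then $\Eu_\nu^{-1}=E_{ij}(x_a,x_{a+1})\,G$ and $\Eu_{s_a\nu}^{-1}=E_{ji}(x_a,x_{a+1})\,s_aG$. After applying $s_a$ to the summands on the left, both sides of \eqref{eq:adjoint} become the sum of the restrictions of
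\[ E_{ij}(x_a,x_{a+1})\,E_{ji}(x_{a+1},x_a)\,f\,(s_ag)\,G.\qedhere \]
\end{proof}

\section{Loop Rotation and Vanishing of the Index}\label{sec:rotation}

Throughout this section $\beta$ is a real Schur root. We show that $H_\nu=0$ for all forbidden $\nu$.

\subsection{Grading an Exceptional Representation}
Put $m_i=m/d_i$. Let $\Gamma$ be the ordinary quiver with vertices $(i,a)$, where $i\in I$ and $a\in\Z/m_i\Z$. For every arrow $j\to i$, it has $g_{ij}$ arrows $(j,b)\to(i,a)$ whenever $a\equiv b$ modulo $\gcd(m_i,m_j)=m/l_{ij}$. Let $\pi$ be the linear map on dimension vectors induced by $(i,a)\mapsto i$.

Quivers of this kind are used in folding \cite{Dem}, and the description of the fields $K_i$ below is modelled on the Laurent series species of \cite{GLS}.

\begin{lem}\label{lem:graded}
There is a representation $N$ of $\Gamma$ over an algebraically closed field, with $\pi(\bdim N)=\beta$, such that $\theta(\pi(\bdim U))\ge0$ for all subrepresentations $U\subseteq N$.
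\end{lem}
\begin{proof}
Choose $q\equiv1\bmod m$, a primitive $m$-th root of unity $\zeta\in\F_q$, and the exceptional representation $M$ over $\F_q$ of dimension vector $\beta$. By Kummer theory, $\F_{q^m}=\F_q(t)$ with $t^m\in\F_q$. Then $K_i=\F_q(t^{m_i})$ and $K_i\cap K_j=\F_q(t^{m_{ij}})$, where $m_{ij}=\lcm(m_i,m_j)$.

Twisting $M$ by the rotation $t\mapsto\zeta t$ gives an exceptional representation with the same dimension vector, which is therefore isomorphic to $M$. So there are $\F_q$-linear automorphisms $\rho$ of the spaces $M_i$ which commute with the arrows and satisfy $\rho\,t^{m_i}=\zeta^{m_i}t^{m_i}\rho$.

Let $\Bbbk=\overline{\F}_q$ and $\overline M=M\otimes_{\F_q}\Bbbk$. Choose representatives $\lambda$ for $\Bbbk^*/\langle\zeta\rangle$, and give degree $s\in\Z/m\Z$ to the generalised eigenspaces of $\rho$ with eigenvalues $\zeta^s\lambda$. The arrows have degree zero, and $t^{m_i}$ is an invertible operator of degree $m_i$ on $\overline M_i$. Set $N_{(i,a)}=\overline M_i^{\,a}$ for $0\le a<m_i$. Then $\pi(\bdim N)=\beta$.

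Each of the $g_{ij}$ maps along $j\to i$ has components $\overline M_j^{\,s}\to\overline M_i^{\,s}$ for $0\le s<m_{ij}$. Using powers of $t^{m_j}$ and $t^{m_i}$, we regard these as maps $N_{(j,\,s\bmod m_j)}\to N_{(i,\,s\bmod m_i)}$. By the Chinese remainder theorem they are indexed by the arrows of $\Gamma$, so $N$ is a representation of $\Gamma$.

Let $U\subseteq N$ be a subrepresentation, and let $\overline U_i\subseteq\overline M_i$ be generated by the spaces $U_{(i,a)}$ under $t^{m_i}$. The arrows commute with $t^{m_{ij}}$, so $\overline U$ is a submodule of $\overline M$. Moreover, $\dim_\Bbbk\overline U_i=d_i\,\pi(\bdim U)_i$.

It remains to show that $\overline\theta(V)=\theta\big(\sum_id_i^{-1}(\dim_\Bbbk V_i)\alpha_i\big)$ is non-negative for all submodules $V\subseteq\overline M$. We have $\overline\theta(V+V')+\overline\theta(V\cap V')=\overline\theta(V)+\overline\theta(V')$, so there is a largest submodule on which $\overline\theta$ attains its minimum. This submodule is Galois stable, hence comes from a subrepresentation of $M$. By Lemma~\ref{lem:theta} the minimum is zero.
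\end{proof}

\subsection{Localisation at Roots of Unity}
An index of degree zero is a constant, so it can be computed at any value of the equivariant parameters. We choose a value at which the fixed points group themselves into flag varieties for $\Gamma$. The change of variables is in the spirit of \cite{BK} and \cite{Rou}.

\begin{thm}\label{thm:vanishing}
If $\nu$ is a forbidden word of weight $\beta$, then $H_\nu=0$.
\end{thm}
\begin{proof}
We must show that $\Ind_\nu(f)=0$ for every $f$ which is homogeneous of degree $\delta(\nu)$. Let $N$ be as in Lemma~\ref{lem:graded}. Choose bases of the spaces $N_{(i,a)}$, and index their union by the pairs $(i,k)$ with $1\le k\le\beta_i$. Let $\omega=\exp(2\pi\sqrt{-1}/m)$. If the basis vector $(i,k)$ lies in $N_{(i,a)}$, we substitute
\[ z_{(i,k)}=\omega^{d_ia}\exp\big(d_i\,y_{(i,k)}\big)\in\C[[y]]. \]
Take two basis vectors lying over the vertices $(i,a)$ and $(j,b)$ of $\Gamma$, with parameters $z,z'$ and $y,y'$.
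\begin{itemize}
\item If $i=j$, then $z-z'$ is a unit when $a\ne b$, and a unit times $y-y'$ when $a=b$.
\item If $i\to j$, then $E_{ij}(z,z')=\pm(\omega^{la}e^{ly}-\omega^{lb}e^{ly'})^{g_{ij}}$ with $l=l_{ij}$. This is a unit times $(y-y')^g$, where $g$ is the number of arrows $(i,a)\to(j,b)$ in $\Gamma$.
\end{itemize}
In both cases the unit is a power series in $y,y'$ which depends only on the two vertices.

A fixed point $\varphi$ determines a word $\tilde\nu$ in the vertices of $\Gamma$ which lifts $\nu$: the letter $\tilde\nu_a$ is the vertex over which the basis vector $\varphi(a)$ lies. Grouping the fixed points according to $\tilde\nu$, we write $\Ind_\nu(f)$ as a sum of expressions
\begin{equation}\label{eq:group}
\sum_{\varphi\text{ of type }\tilde\nu}G_{\tilde\nu}(y_{\varphi(1)},\dots,y_{\varphi(r)})\,
\frac{\prod_{a<b}\prod_{\tilde\nu_a\to\tilde\nu_b}(y_{\varphi(b)}-y_{\varphi(a)})}{\prod_{a<b,\ \tilde\nu_a=\tilde\nu_b}(y_{\varphi(b)}-y_{\varphi(a)})},
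\end{equation}
where each $G_{\tilde\nu}$ is a power series.

Let $\mathcal F$ be the variety of flags $N^1\subset\dots\subset N^r=N$ of graded subspaces of type $\tilde\nu$. It is a product of complete flag varieties. Its torus fixed points are the $\varphi$ of type $\tilde\nu$, and the denominator in \eqref{eq:group} is the product of the tangent weights at $\varphi$.

Let $\mathcal E$ be the bundle on $\mathcal F$ whose fibre is the space of all representations of $\Gamma$ on the underlying graded space of $N$, modulo those which preserve the flag. The numerator in \eqref{eq:group} is the product of the weights of $\mathcal E$ at $\varphi$. We apply the localisation formula \cite{EG} to each homogeneous component of $G_{\tilde\nu}$. It shows that \eqref{eq:group} is a power series in $y$ whose constant term is
\[ \int_{\mathcal F}G_{\tilde\nu}(\xi_1,\dots,\xi_r)\,c_{\mathrm{top}}(\mathcal E),\qquad\xi_a=c_1(N^a/N^{a-1}), \]
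computed in the Chow ring of $\mathcal F$ with complex coefficients.

The representation $N$ defines a section of $\mathcal E$, whose zeros are the flags of subrepresentations. As $\nu$ is forbidden, there are no zeros by Lemma~\ref{lem:graded}. Hence $c_{\mathrm{top}}(\mathcal E)=0$. So the constant $\Ind_\nu(f)$ is a sum of power series without constant term, and it vanishes.
\end{proof}

\section{Counting Polynomials}\label{sec:count}

\begin{thm}\label{thm:count}
Let $M$ be an exceptional representation over $\F_q$ with dimension vector $\beta$. Then
\[ |\Fl_\nu(M)|=h_\nu(q) \]
for every word $\nu$ of weight $\beta$. The module $L(\beta)$ is simple, and its character specialises to $\ch M$ at $v=\sqrt q$.
\end{thm}
\begin{proof}
Both $\ch M$ and $\ch L(\beta)$ are Serre functions. They vanish on forbidden words, by Lemma~\ref{lem:theta} and Theorem~\ref{thm:vanishing}. They take the value $[\beta]!$ on $o(\beta)$, by \eqref{eq:sorted} and \eqref{eq:top}. By Lemma~\ref{lem:unique} they agree for all but finitely many $q$.

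Now let $q$ be arbitrary, and let $s=1+mk$ with $k\geq0$. The fields $K_i$ and $\mathrm{End}(M)$ remain fields after tensoring with $\F_{q^s}$, so $M_s=M\otimes\F_{q^s}$ is exceptional over $\F_{q^s}$. The sets $\Fl_\nu(M_s)$ are the sets of $\F_{q^s}$-points of one variety over $\F_q$. By the rationality of its zeta function, $|\Fl_\nu(M_s)|-h_\nu(q^s)$ is a linear combination of sequences $k\mapsto\lambda^k$ with $\lambda\neq0$. It vanishes for large $k$, hence also for $k=0$.

Finally, the character of any composition factor of $L(\beta)$ vanishes on forbidden words. It is thus a non-zero multiple of $\ch L(\beta)$ over $\Q(v)$. By (H3), its value on $o(\beta)$ is a non-zero element of $[\beta]!\cdot\N[v^{\pm1}]$. These values add up to $[\beta]!$, so there is only one composition factor.
\end{proof}

\begin{cor}\label{cor:rupel}
If $M$ is rigid, then $|\Gr_e(M)|$ is given by a polynomial in $q$ with non-negative integer coefficients.
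\end{cor}
\begin{proof}
For exceptional $M$ this follows from Theorem~\ref{thm:count}, \eqref{eq:sorted} and (H3). Let $M=M'\oplus M''$, and send $U\subseteq M$ to the pair formed by $U'=U\cap M'$ and the image $U''$ of $U$ in $M''$. The fibre over $(U',U'')$ is $\Hom(U'',M'/U')$. The space $\Ext^1(U'',M'/U')$ is a quotient of $\Ext^1(M'',M')=0$, so the fibre has $q^{\langle\bdim U'',\,\bdim M'/U'\rangle}$ elements. We conclude by induction on the number of summands.
\end{proof}

For $M$ exceptional of dimension vector $\beta$, we denote this polynomial by $p_{\beta,e}(q)$.

\section{Positivity for Quantum Cluster Algebras}\label{sec:cluster}

\subsection{Quantum Seeds}
A quantum cluster algebra is determined by an integer matrix $\widetilde B$ with $n$ columns and a skew-symmetric integer matrix $\Lambda$ such that $\widetilde B^T\Lambda=(D\mid0)$, where $D$ is diagonal with positive entries \cite{BZ}. The top square block $B$ of $\widetilde B$ is the \textbf{principal part}. The initial quantum torus has a basis of monomials $X^a$, with
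\[ X^aX^b=v^{\Lambda(a,b)/2}X^{a+b}. \]
Each seed $\sigma$ has its own monomials $X_\sigma^a$. The first $n$ variables are mutable and the others are frozen; we invert the frozen ones. The algebra is of \textbf{acyclic type} if, for some seed, the quiver with an arrow $k\to j$ whenever $b_{jk}>0$ has no oriented cycles.

We need four results.
\begin{itemize}
\item[(Q1)] Every cluster variable is a linear combination of the monomials of any seed \cite[\S5]{BZ}.
\item[(Q2)] Let $\sigma'$ be the mutation of $\sigma$ at $k$, and let $y\neq0$ be the $k$-th column of the exchange matrix of $\sigma$. Then $Y=X_\sigma^y$ is also a monomial of $\sigma'$. If $a_k\geq0$, then $X_{\sigma'}^a=X_\sigma^{a'}g(Y)$ for some $a'$ and some polynomial $g$ of degree $a_k$ with $g(0)=1$ \cite[\S4]{BZ}.
\item[(Q3)] Up to a common power of $v^{1/2}$, the coefficients of a cluster variable in a seed depend only on the principal part of that seed, on $D$, and on the sequence of mutations which produces the variable \cite[Theorem~5.3]{Tra}.
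\item[(Q4)] Suppose that $D=\mathrm{diag}(2d_j)$ and $d_jb_{jk}=\langle\alpha_j,\alpha_k\rangle-\langle\alpha_k,\alpha_j\rangle$. The non-initial cluster variables correspond to the real Schur roots $\beta$. Up to a frozen Laurent monomial and a power of $v^{1/2}$, they are
\[ \sum_ev^{-\langle e,\beta-e\rangle}\,p_{\beta,e}(v^2)\,X^{g+\widetilde Be}, \]
where the mutable coordinates of $g$ are $g_j=-\langle\alpha_j,\beta\rangle/d_j$.
\end{itemize}
Statement (Q4) is the main theorem of \cite{Rup15}, written with $q=v^2$ and combined with (Q3).

Doubling $\Lambda$ while taking a square root of $v$ does not change the algebra, so we may always assume that $D$ is even. Every acyclic principal part then has the form in (Q4), with $c_{jk}=-|b_{jk}|$ for $j\ne k$. By (Q3), it is enough to prove positivity for one convenient choice of frozen variables, which we now make.

\subsection{Construction of a Positive Family}
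We enlarge $C$ by a vertex $j'$ for each $j\in I$, joined only to $j$, with $d_{j'}=d_j$ and $(\alpha_j,\alpha_{j'})=-d_j$. From now on, modules are taken over the quiver Hecke algebras of the enlarged matrix. Consider the sequence
\[ (i_1,\dots,i_{3n})=(1,\dots,n,\ 1',\dots,n',\ 1,\dots,n) \]
and the quantum torus on $\Z^{3n}$ with
\[ \Lambda(a,b)=\sum_{k<l}(\alpha_{i_k},\alpha_{i_l})(a_lb_k-a_kb_l). \]
For a linear combination of words $\chi$, we put
\[ \Psi(\chi)=\sum_{a\in\N^{3n}}\frac{\chi(i_1^{a_1}\cdots i_{3n}^{a_{3n}})}{\prod_k[a_k]_{i_k}!}\,X^a. \]
This is a Feigin map; its relation to cluster characters was found in \cite{BR,RupF}. It turns the shuffle product into the product of the torus. Indeed, the shuffles inside one block $i_k^{a_k}$ add up to a quantum binomial coefficient, and the pairs of letters in different blocks contribute $v^{\Lambda/2}$.

Write the elements of $\Z^{3n}$ as $\mb u(a)+\sum_jk_j\mb t_j+\mb w(b)$ according to the three parts of the sequence, where $a,b\in\Z^I$. We have
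\begin{gather*}
\Lambda(\mb u(a),\mb u(b))=\Lambda(\mb w(a),\mb w(b))=\langle a,b\rangle-\langle b,a\rangle,\qquad\Lambda(\mb u(a),\mb w(b))=-(a,b),\\
\Lambda(\mb u(a),\mb t_j)=\Lambda(\mb t_j,\mb w(a))=d_ja_j.
\end{gather*}
For $\mb y(e)=\mb u(e)-\mb w(e)$ this gives
\begin{equation}\label{eq:y}
\begin{gathered}
\Lambda(\mb y(e),\mb u(a))=-2\langle a,e\rangle,\qquad\Lambda(\mb y(e),\mb w(a))=-2\langle e,a\rangle,\\
\Lambda(\mb y(e),\mb t_j)=2d_je_j.
\end{gathered}
\end{equation}

Let $P_j$ and $J_j$ be the indecomposable projective and injective representations of the original valued quiver at $j$. Then $\langle\bdim P_j,e\rangle=\langle e,\bdim J_j\rangle=d_je_j$. By \eqref{eq:y}, the vectors
\[ \mb f_j=\mb u(\bdim P_j)+\mb t_j,\qquad\mb f_j'=\mb t_j+\mb w(\bdim J_j) \]
are orthogonal to all $\mb y(e)$. By acyclicity, the $\mb t_j,\mb f_j,\mb f_j'$ form a basis of $\Z^{3n}$, and the $\mb t_j$-coordinate of a vector $a$ in this basis is $\Lambda(\mb y(\alpha_j),a)/2d_j$.

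Let $\widetilde B$ have the columns $\mb y(\alpha_k)$, written in this basis. By \eqref{eq:y}, the pair $(\Lambda,\widetilde B)$ satisfies the hypotheses of (Q4). We denote its quantum cluster algebra by $\mathcal A$. The initial mutable variables are the $X^{\mb t_j}$, and the frozen variables are the $X^{\mb f_j}$ and $X^{\mb f_j'}$.

\begin{defi}
Choose one simple module in each class up to isomorphism and shift. Let $\mathcal B$ be the family of those elements $\Psi(\ch L)$ which are non-zero, and let $\mathcal P$ be its $\N[v^{\pm1/2}]$-span. An element is \textbf{positive in $\sigma$} if it is an $\N[v^{\pm1/2}]$-linear combination of the $X_\sigma^a$.
\end{defi}

\begin{prop}\label{prop:family}
\begin{enumerate}
\item $\mathcal P$ is closed under products, and its elements are positive in the initial seed.
\item $\mathcal B$ is linearly independent over $\Q(v^{1/2})$.
\item $\mathcal P$ contains the frozen variables. It contains every cluster variable of $\mathcal A$, up to multiplication by a frozen Laurent monomial.
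\item Every element of $\mathcal B$ is a $\Q(v^{1/2})$-linear combination of the monomials of any seed.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The set $\mathcal P$ contains $\Psi(\ch L)$ for every module $L$. Now apply (H2) and (H3).

(2) We show that a simple $L$ with $\Psi(\ch L)\ne0$ is determined, up to shift, by the lexicographically largest exponent in $\Psi(\ch L)$. We argue for an arbitrary sequence $(i_1,\dots,i_s)$, by induction on $s$. For $s=0$ the module is the trivial one.

Let $(a,L')$ be given by (H4) for $i=i_1$, and take a word $i_1^{b_1}\cdots i_s^{b_s}$ of $L$. Deleting suitable letters $i_1$ yields a word of $L'$. This word cannot begin with $i_1$, so the whole first block has been deleted. Therefore $L'$ has non-zero image for the sequence $(i_2,\dots,i_s)$. By (H4), the largest exponent for $L$ consists of $a$ followed by the largest exponent for $L'$. By induction it determines $(a,L')$, and hence $L$.

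(3) The one-letter word $j'$ is a character, and its image is $X^{\mb t_j}$. For a real Schur root $\beta$ of the original quiver, Theorem~\ref{thm:count} and \eqref{eq:sorted} give
\[ \Psi(\ch L(\beta))=\sum_ev^{-\langle e,\beta-e\rangle}\,p_{\beta,e}(v^2)\,X^{\mb w(\beta)+\mb y(e)}. \]
The $\mb t_j$-coordinate of $\mb w(\beta)$ is $-\langle\alpha_j,\beta\rangle/d_j$. By (Q4), this accounts for all non-initial cluster variables.

Now orient the new edges as $j'\to j$, and apply Theorem~\ref{thm:count} to the projective representation at $j'$. It is exceptional, it has radical $P_j$, and it is generated by its component at $j'$. So it has flags of type $o(a)\,j'\,o(b)$ only for $a=\bdim P_j$ and $b=0$, and the image of its character is $X^{\mb f_j}$. Dually, the injective representation at $j'$ for the orientation $j\to j'$ gives $X^{\mb f_j'}$. Both are characters of modules over the same family of algebras, since these do not depend on the orientation.

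(4) By (H1), $\mathcal B$ lies in the $\Q(v^{1/2})$-algebra generated by the images of the one-letter words. These images are $X^{\mb t_j}$ and $\Psi(\ch L(\alpha_j))$, which belong to $\mathcal A$ by the proof of (3). Now apply (Q1).
\end{proof}

\subsection{Passing to All Seeds}
Let $\sigma$ be a seed of $\mathcal A$. Multiply each of its mutable variables by a frozen Laurent monomial so that it lies in $\mathcal P$. The exponents of these elements and of the frozen variables form a basis of $\Z^{3n}$. Let $\Sigma_\sigma$ be the monoid generated by this basis. For $a\in\Sigma_\sigma$, the mutable coordinates of $a$ are non-negative and $X_\sigma^a\in\mathcal P$. Any finite subset of $\Z^{3n}$ is moved into $\Sigma_\sigma$ by adding a suitable element of $\Sigma_\sigma$.

The first of the next two lemmas is close to arguments with pointed elements in \cite{Qin17}. The second is the positivity argument for monoidal categorifications \cite{HL,KKKO}.

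\begin{lem}\label{lem:mon}
Let $\sigma'$ be the mutation of $\sigma$ at $k$, and suppose that all elements of $\mathcal B$ are positive in $\sigma$. Then $X_{\sigma'}^a\in v^{\Z/2}\mathcal B$ for every $a\in\Sigma_{\sigma'}$.
\end{lem}
\begin{proof}
Write $X_{\sigma'}^a=\sum_{Z\in\mathcal B}n_ZZ$ with $n_Z\in\N[v^{\pm1/2}]$, and write $X_{\sigma'}^a=X_\sigma^{a'}g(Y)$ as in (Q2). Let $n_Z\neq0$. By positivity in $\sigma$ no cancellation occurs, so $Z=X_\sigma^{a'}f(Y)$ for a polynomial $f$ with $\deg f\le\deg g$.

By Proposition~\ref{prop:family}(4), the element $G=(X_{\sigma'}^a)^{-1}Z$ lies in the quantum torus of $\sigma'$ over $\Q(v^{1/2})$. It satisfies $g(Y)G=f(Y)$. Decompose $G$ according to the classes of its exponents modulo the exponent of $Y$. Since the torus is a domain, only the trivial class occurs, so $G$ is a Laurent polynomial in $Y$. As $g(0)=1$ and $\deg f\le\deg g$, it is constant.

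Thus every $Z$ which occurs is proportional to $X_{\sigma'}^a$. By Proposition~\ref{prop:family}(2) there is only one such $Z$. Comparing the coefficients of $X_\sigma^{a'}$ shows that $n_Z$ is invertible in $\N[v^{\pm1/2}]$, so it is a power of $v^{1/2}$.
\end{proof}

\begin{lem}\label{lem:pos}
Suppose that $X_\sigma^a\in v^{\Z/2}\mathcal B$ for every $a\in\Sigma_\sigma$. Then all elements of $\mathcal B$ are positive in $\sigma$.
\end{lem}
\begin{proof}
Let $Z\in\mathcal B$, and write $Z=\sum_a\gamma_aX_\sigma^a$ with $\gamma_a\in\Q(v^{1/2})$. Choose $b\in\Sigma_\sigma$ such that $a+b\in\Sigma_\sigma$ whenever $\gamma_a\neq0$. Up to powers of $v^{1/2}$, the $X_\sigma^{a+b}$ are distinct members of $\mathcal B$, and the $\gamma_a$ are their coefficients in $X_\sigma^bZ$. This product lies in $\mathcal P$. By the linear independence of $\mathcal B$, all $\gamma_a$ lie in $\N[v^{\pm1/2}]$.
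\end{proof}

\begin{thm}\label{thm:main}
In a skew-symmetrisable quantum cluster algebra of acyclic type, with arbitrary frozen variables, every cluster variable is positive in every seed.
\end{thm}
\begin{proof}
By (Q3) it suffices to treat $\mathcal A$. The elements of $\mathcal B$ are positive in the initial seed, by Proposition~\ref{prop:family}(1). Lemmas~\ref{lem:mon} and~\ref{lem:pos} carry this property from a seed to each of its neighbours, so it holds in all seeds. By Proposition~\ref{prop:family}(3), every cluster variable is a frozen Laurent monomial times an element of $\mathcal P$.
\end{proof}

\section{Special Cases}\label{sec:special}

\subsection{Ordinary Quivers}
If all $d_i$ equal $1$, then $\Gamma$ is the given quiver. The index is then, up to sign, the equivariant integral over a product of flag varieties against the Euler class of the bundle $\mathcal E$. In this case the modules $L(\beta)$ fit into the geometric description of quiver Hecke algebras in \cite{VV}, and Theorem~\ref{thm:main} recovers the positivity theorem of \cite{KQ}.

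\subsection{The Example of the Introduction}
Here $(d_1,d_2)=(3,2)$, the arrow is $2\to1$, and $Q_{12}(x,y)=x^2-y^3$. The quiver $\Gamma$ is complete bipartite, with three sources and two sinks. Let $\beta=(2,5)$, $e=(1,1)$ and $\nu=o(e)\,o(\beta-e)=1212222$.

The denominator of $\Eu_\nu$ is $x_3^2-x_2^3$. So $H_\nu$ is the tensor product of the coinvariant algebras in $x_1,x_3$ and in $x_2,x_4,\dots,x_7$, divided by the annihilator of this class. In the first factor $x_3^2=0$. The second factor is free over $\C[x_2]/(x_2^5)$, and its fibre is the coinvariant algebra in four variables. Hence
\[ h_\nu(q)=(1+q^3)(1+q^2)\prod_{a=1}^4\frac{1-q^{2a}}{1-q^2}. \]
By \eqref{eq:sorted}, $p_{\beta,e}(q)=(1+q^3)(1+q^2)$. Since $\langle e,\beta-e\rangle=5$, the corresponding coefficient of the cluster variable is $v^{-5}+v^{-1}+v+v^5$.

\section{Open Problems and Further Research Directions}

\subsection{Beyond acyclic type}
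Lemmas~\ref{lem:mon} and~\ref{lem:pos} apply to any quantum cluster algebra which has a family as in Proposition~\ref{prop:family}. Our construction of such a family needs an acyclic seed, and we do not know a replacement in general.

\subsection{Decomposable rigid representations}
The module $L(\beta)$ is defined for every dimension vector. We have identified its character only when $\beta$ is a real Schur root. The remaining part of the conjecture in \cite{RupF} concerns decomposable rigid representations, for which we have proved positivity of the counting polynomials but not irreducibility of the character.

\subsection{Cellular decompositions}
Corollary~\ref{cor:rupel} would also follow from affine pavings defined over $\F_q$. Already for ordinary quivers, the existence of pavings for all rigid representations is a conjecture of \cite{CEFR}. It would be interesting to find bases of the rings $H_\nu$ which could index the cells, as the fixed points do in \cite{LP}.

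\end{document}
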